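\documentclass[12pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\fq}{\mathbb F_q}
\newcommand{\fp}{\mathbb F_p}
\newcommand{\zed}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\ve}{\varepsilon}
\newcommand{\tp}{\mathsf T}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}{Conjecture}

\begin{document}

\title[Super strong approximation]{VARIETIES OF MARKOFF TYPE AND\\ SUPER STRONG APPROXIMATION}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{\bf Introduction}

The main result of this paper is super strong approximation for almost all varieties of Markoff type in sufficiently many variables: over a large finite field their Vieta involutions generate an expander. We deduce that a fixed integral variety of this kind, in general position, carries modulo every prime $p$ an expander on all but a proportion $O(1/p)$ of its points.

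We start with the definitions. A polynomial is \emph{multi-affine} if it has degree at most one in each variable. For $n\ge 3$ we say that $F$ is of \emph{Markoff type} if
\begin{equation}\label{type}
F=x_1^2+\dots+x_n^2+G(x_1,\dots,x_n),\qquad G \text{ multi-affine}.
\end{equation}
The choice $G=-a\,x_1\cdots x_n$ gives the Markoff--Hurwitz polynomials, and $n=a=3$ gives Markoff's. Since
\begin{equation}\label{taylor}
F(x+te_i)=F(x)+t\,\partial_iF(x)+t^2,
\end{equation}
the \emph{Vieta involutions}
$$R_i(x)=x-\partial_iF(x)\,e_i\qquad (1\le i\le n)$$
preserve $F$. Let $\Gamma$ be the group that they generate. We write $X_F(q)$ for the set of zeros of $F$ in $\fq^n$, and $X_F^*(q)$ for the subset on which $\nabla F\neq0$. The points removed are exactly the fixed points of $\Gamma$. The \emph{Vieta graph} joins each $x\in X_F^*(q)$ to $R_1x,\dots,R_nx$. It is an \emph{$\ve$-expander} if
\begin{equation}\label{gap}
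\sum_{i=1}^n\|f\circ R_i-f\|^2\ge\ve\|f\|^2
\end{equation}
for every real function $f$ on $X^*_F(q)$ with sum zero, the norm being that of $\ell^2$. Such a graph is connected and has diameter $O_{n,\ve}(\log q)$.

For Markoff's polynomial, Bourgain, Gamburd and Sarnak \cite{BGS16b}, \cite{BGS26} constructed a giant component and proved connectivity for almost all primes. Chen \cite{Che24} obtained connectivity for all large primes (see also \cite{Mar25}), and a preprint of Jabara \cite{Jab26} treats all $p\ge5$. Other cubic surfaces of Markoff type are dealt with in \cite{Kin26}, \cite{Che26}. The quantitative question, raised in \cite{BGS16a}, remains open.

\begin{conjecture}[Super Strong Approximation]\label{con}
The Vieta graphs of Markoff's polynomial modulo the primes $p\ge5$ are $\ve$-expanders for a fixed $\ve>0$.
\end{conjecture}

There is numerical evidence for this \cite{dCL22}. It is also known that the eigenvalues follow the Kesten--McKay law \cite{dCM21} and that the graphs are $2$-connected for large $p$ \cite{MYY26}. In more variables, giant components of the Markoff--Hurwitz graphs were found by Vyugin \cite{Vyu25} and by Satake and Yamasaki \cite{SY26}. The latter authors conjecture expansion for every $n$, and for $n=4$ they announce an expanding subgraph on about $p^2$ of the roughly $p^3$ vertices.

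To our knowledge, a uniform spectral gap for Vieta involutions has been available only where the action can be linearized, as on quadrics or on the Cayley cubic. The proofs for linear groups \cite{BG08} rest on product theorems and on high multiplicity of eigenvalues, and neither has a known counterpart here. The nonlinear expanders of Caprace and Kassabov \cite{CK22} come from property (T). This fails for $\Gamma$ whenever $x_1\cdots x_n$ occurs in $F$, since the degree count in Lemma \ref{free} then shows that $\Gamma$ is a free product.

Our first result says that any polynomial of Markoff type in many variables has a spectral gap once its terms of bounded degree are chosen at random. Let $\cP_d$ be the space of multi-affine polynomials in $x_1,\dots,x_n$ of degree at most $d$.

\begin{theorem}\label{t1}
There are absolute constants $n_0$ and $d_0$ such that for each $n\ge n_0$ the following holds with some $\ve=\ve(n)>0$. Let $\fq$ be a finite field, let $F_0$ be of Markoff type over $\fq$, and let $d_0\le d\le n$. For all but a proportion $O_n(q^{-n/3})$ of the $G\in\cP_d(\fq)$, the Vieta graph on $X^*_{F_0+G}(q)$ is an $\ve$-expander.
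\end{theorem}

With $d=n$ this is a statement about almost all varieties of Markoff type. With $d=d_0$ it applies to the Markoff--Hurwitz equation with lower order terms,
$$x_1^2+\dots+x_n^2+G(x)=a\,x_1\cdots x_n .$$
No nonsingular point is excluded, so the theorem includes the transitivity of $\Gamma$.

At the cost of a factor $q$ in the exceptional proportion, the conclusion holds for all level sets of $F_0+G$ at once, and the bound can still be summed over primes. Thus, if $F_0$ is integral, then for almost every $G$ with coefficients in $\widehat\zed$ all level sets are $\ve$-expanders modulo all large primes. If instead the coefficients of $G$ are random integers in $[1,H]$, then with probability $1-O_n(P^{2-n/3})$ the same is true for all primes $P\le p\le H$. For these $p$, an integer point that is nonsingular modulo $p$ reaches every nonsingular residue class on its level set in $O(\log p)$ Vieta moves.

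The second result concerns a single variety and all primes.

\begin{theorem}\label{t2}
There is an absolute constant $n_1$ such that for $n\ge n_1$ the space of polynomials \eqref{type} has a nonempty Zariski open subset $\mathcal U$, defined over $\mathbb Q$, with the following property. If $F\in\mathcal U$ has integer coefficients, then there is an $\ve>0$, and for every prime $p$ a set $\cC(p)\subset X_F(p)$, such that
$$|X_F(p)\setminus\cC(p)|\ll_F p^{n-2}$$
and every $S\subset\cC(p)$ with $|S|\le\frac12|\cC(p)|$ is joined to $\cC(p)\setminus S$ by at least $\ve|S|$ edges.
\end{theorem}

Here $|X_F(p)|\asymp p^{n-1}$ for large $p$, and $\mathcal U$ is given by an explicit rank condition on the terms of bounded degree; see \eqref{rank}.

We do not prove Conjecture \ref{con}, nor its analogue for the unperturbed Markoff--Hurwitz equation. The argument needs many more free coefficients than variables. Its constants are large, and we have not tried to reduce them: it gives $n_0=10^7$, $d_0=168000$ and $n_1=n_0+1+2^{n_0+1}$.

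The proof has three stages, whose names we borrow from \cite{BGS16b}. In Section \ref{s2} we prepare for them by cutting the variety into cubic surfaces of Markoff type. On these a random walk of length about $\log q$ usually spreads over a small power of $q$ points. The argument follows the girth estimate of \cite{GHSSV09} and the use of Kesten's theorem in \cite{BG08}.

Section \ref{s3}, the \emph{endgame}, contains the main idea. We apply the trace method, as in \cite{BS87}, to walks of length $O(\log q)$. For random graphs this normally takes on the order of $\log q$ independent choices (compare \cite{MOP19}), whereas $G$ has a bounded number of coefficients. Our walks, however, spend almost all their time inside a bounded number of cubic surfaces, so they see only a bounded number of linear functionals of $G$. This leaves room to perturb $G$ so as to randomize one short passage of the walk and change nothing else.

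In Section \ref{s4}, the \emph{middle game}, we use analyticity in the time variable to bring the estimate down from times of order $\log q$ to bounded times. Complex interpolation is applied to products of non-commuting exponentials in a similar spirit in \cite{SBT17}.

Section \ref{s5}, the \emph{opening}, shows that an almost invariant function cannot be concentrated on the points from which the walk fails to spread. The two theorems are deduced in Section \ref{s6}.

\section{Preliminaries}\label{s2}

Until the proof of Theorem \ref{t2}, we have $n\ge n_0=10^7$ and $F=F_0+G$, with $G$ uniformly distributed in $\cP_d(\fq)$. We put $X=X_F(q)$ and $X^*=X^*_F(q)$. Implied constants depend only on $n$. We assume that $q$ is large in terms of $n$, since Theorem \ref{t1} is vacuous otherwise. Set
$$\gamma=\tfrac1{400},\qquad s=42000,\qquad d_0=4s,\qquad b=\lfloor n/6\rfloor,$$
so that
\begin{equation}\label{const}
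b\ge20s,\qquad \gamma sb/5=21b\ge3n .
\end{equation}
For $K\subset\{1,\dots,n\}$, the \emph{$K$-slice} through $x\in\fq^n$ is the set of points that agree with $x$ outside $K$. The restriction of $F$ to a $K$-slice is of Markoff type, and it determines the action of the $R_i$, $i\in K$, on that slice. Operators are identified with matrices by $(Lf)(x)=\sum_yL(x,y)f(y)$.

\subsection{Analysis of the cubic sections}

Let $I$ be a set of three indices. The group $\Lambda=\zed/2*\zed/2*\zed/2$ acts on $\fq^n$ through the $R_i$, $i\in I$. Put
$$r=\lfloor\tfrac18\log_2q\rfloor,\qquad \tau=r/4 .$$
We call $x$ \emph{$I$-free} if the points $wx$, for $w\in\Lambda$ of length at most $r$, are distinct.

\begin{lemma}\label{free}
Fix $x\in\fq^n$ and a polynomial $F'$ of Markoff type. Let $Q$ be a uniformly random linear combination of the seven nonconstant multi-affine monomials in the variables indexed by $I$. The probability that $x$ is not $I$-free for $F'+Q$ is at most $3q^{-1/2}$.
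\end{lemma}

\begin{proof}
We work in the $I$-slice through $x$. There the seven nonconstant multi-affine coefficients of $F'+Q$ form a uniformly distributed vector $\theta\in\fq^7$. Let $w$ be a reduced word of length $l\ge1$. The coordinates of $wx$ are polynomials in $\theta$. Each letter turns a degree bound $D$ into $2D+1$, so their degrees are less than $2^l$.

We claim that $wx-x$ is not the zero polynomial. Take first $x_1^2+x_2^2+x_3^2-x_1x_2x_3$, and apply the letters of $w$ in turn to the triple of indeterminates. Each letter replaces one entry by the product of the other two minus that entry. By induction, the entry changed last has degree strictly larger than the other two. Hence $w$ moves some point of $\overline{\mathbb F}_q^{\,3}$. Translations preserve the form \eqref{type}, so on translating this point to $x$ we find $\theta\in\overline{\mathbb F}_q^{\,7}$ with $wx\ne x$.

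A nonzero polynomial of degree $D$ vanishes on a proportion at most $D/q$ of $\fq^7$. There are fewer than $3\cdot4^r$ nontrivial reduced words of length at most $2r$. The probability that one of them fixes $x$ is therefore at most $3\cdot16^r/q\le3q^{-1/2}$.
\end{proof}

Let $\Delta_If=f-\frac13\sum_{i\in I}f\circ R_i$. This operator is self-adjoint and nonnegative, so $\|e^{-z\Delta_I}\|\le1$ for $\re z\ge0$. For $t\ge 0$ the matrix $e^{-t\Delta_I}$ is symmetric and stochastic.

\begin{lemma}\label{heat}
If $x$ or $y$ is $I$-free and $\tau\le t\le2\tau$, then $e^{-t\Delta_I}(x,y)\le3q^{-\gamma}$.
\end{lemma}

\begin{proof}
By symmetry we may assume that $x$ is $I$-free. We have $e^{-t\Delta_I}(x,y)=\sum_{wx=y}h_t(w)$, where $h_t$ is the law of the simple random walk on $\Lambda$ after a Poisson number of steps of mean $t$. The averaging operator of the $3$-regular tree has norm $2\sqrt2/3<1-\frac1{18}$ \cite{Kes59}, so $h_t(w)\le e^{-t/18}$. At most one $w$ in the sum has length $\le r$, and the probability of more than $r$ steps is at most $2^{-r}e^t$. The sum is thus at most
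\[e^{-r/72}+2^{-r}e^{r/2}\le2e^{-r/72}\le3q^{-1/400}.\qedhere\]
\end{proof}

\subsection{Incidence graph for two families of slices}

Split $\{1,\dots,n\}$ into sets $A$ and $B$, each with at least $\lfloor n/2\rfloor$ elements, and write $x=(a,u)\in\fq^A\times\fq^B$. Everything proved below remains true with $A$ and $B$ exchanged. Define
\begin{equation}\label{J}
J_A(x,y)=\begin{cases}q^{1-|A|}&\text{if $x\ne y$ lie in one $A$-slice},\\ q^{-|A|}&\text{if }x=y,\\ 0&\text{otherwise},\end{cases}
\end{equation}
and regard $J_A$ as an operator on $\ell^2(X)$. An $A$-slice contains at most $2q^{|A|-1}$ points of $X$, so the row sums of $J_A$, and its norm, are at most $2$.

\begin{proposition}\label{inc}
With probability $1-O(q^{-n/3})$, every real $f\in\ell^2(X)$ with sum zero satisfies
$$\langle J_Af,f\rangle+\langle J_Bf,f\rangle\le1.1\,\|f\|^2 .$$
\end{proposition}

\begin{proof}
For functions $g$ on $\fq^B$ and $g'$ on $\fq^A$, define functions on $X$ by
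$$(V_Ag)(a,u)=q^{(1-|A|)/2}g(u),\qquad (V_Bg')(a,u)=q^{(1-|B|)/2}g'(a).$$
Then $J_A\le V_AV_A^*$ and $J_B\le V_BV_B^*$ as quadratic forms.

Suppose that $F(\cdot,u)$ is a product of two nonconstant polynomials over $\overline{\mathbb F}_q$. It is monic and quadratic in each variable. So each factor has degree one in each variable, with constant leading coefficient, and is therefore affine linear. In particular all $\binom{|A|}3$ cubic coefficients of $F(\cdot,u)$ vanish. The probability that this happens for some $u$ is at most $q^{|B|-\binom{|A|}3}\le q^{-n}$. Otherwise the Lang--Weil estimate for absolutely irreducible hypersurfaces \cite{LW54} gives $q^{|A|-1}(1+O(q^{-1/2}))$ points of $X$ in every $A$-slice. We may therefore assume that $\|V_A\|^2\le1.05$, and likewise that $\|V_B\|^2\le1.05$.

Next consider the matrix $E(a,u)=1_X(a,u)-1/q$, whose entries have mean zero. Suppose that $a_i\ne a_i'$ and $u_j\ne u_j'$. Combinations of $1,x_i,x_j,x_ix_j$ take arbitrary values on $\{a,a'\}\times\{u,u'\}$, so the four corresponding entries are independent. Only terms with $a=a'$ or $u=u'$ contribute to the fourth moment, whence
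$$\E\,\|E\|^4\le\E\tr(EE^\tp)^2\le2q^{2n-\lfloor n/2\rfloor}.$$
Thus $\|E\|\le\frac1{20}q^{n/2-1}$ with probability $1-O(q^{4-\lfloor n/2\rfloor})$.

Put $g=V_A^*f$, $g'=V_B^*f$ and $\Sigma=\|g\|^2+\|g'\|^2$. Since $g$ has sum zero,
$$\langle V_Ag,V_Bg'\rangle=q^{1-n/2}\sum_{a,u}E(a,u)g'(a)g(u)\le\tfrac1{20}\|g\|\,\|g'\|.$$
Hence $\Sigma=\langle f,V_Ag+V_Bg'\rangle\le\|f\|(1.1\,\Sigma)^{1/2}$, which gives the result.
\end{proof}

\section{Endgame}\label{s3}

\subsection{Passes and sweeps}

Choose disjoint triples $I_1,\dots,I_b\subset B$, which we call \emph{blocks}. Write $\Delta_j=\Delta_{I_j}$ and
$$M_z=e^{-z\Delta_1}\cdots e^{-z\Delta_b}.$$
For $t\ge 0$ this is the walk that spends time $t$ in each block in turn. Suppose that $y$ and $v$ agree outside the blocks, and let $y^{(j)}$ agree with $v$ on $I_1,\dots,I_j$ and with $y$ elsewhere. We call $y=y^{(0)},y^{(1)},\dots,y^{(b)}=v$ the \emph{pass} from $y$ to $v$. Then
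\begin{equation}\label{pass}
M_z(y,v)=\prod_{j=1}^be^{-z\Delta_j}\big(y^{(j-1)},y^{(j)}\big),
\end{equation}
and all other entries of $M_z$ vanish.

Let $C_z(y,v)=M_z(y,v)$ if there are at most $b/10$ indices $j$ for which $y^{(j-1)}$ is not $I_j$-free, and let all other entries of $C_z$ be zero. The entry $C_z(y,v)$ depends on $F$ only through its restrictions to the \emph{slices of the pass}, that is, the $I_j$-slices through $y^{(j-1)}$ for $1\le j\le b$.

Sort the passes by their set of non-free indices. This writes $C_z$ as a sum of at most $2^b$ products
\begin{equation}\label{prod}
\chi_1e^{-z\Delta_1}\cdots\chi_be^{-z\Delta_b},
\end{equation}
where each $\chi_j$ is multiplication by an indicator function that does not depend on $z$.

The \emph{sweep} $\sigma$ is the composition of the $R_i$, $i\in A$, applied in increasing order of $i$. Put $Uf=f\circ\sigma$. The operators $M_z$, $C_z$ and $U$ preserve $\ell^2(X)$, and on this space we set
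$$W_z=C_z^\tp\,(U-J_A)\,C_z .$$

\subsection{Use of the trace method}

\begin{proposition}\label{end}
With probability $1-O(q^{-n})$ we have $\|W_t\|\ll 1/q$ for all $t\in[\tau,2\tau]$.
\end{proposition}

\begin{proof}
We shall show that for each $t\in[\tau,2\tau]$
\begin{equation}\label{moment}
\E\tr\,(W_t^\tp W_t)^{s/2}\ll q^{-2n}.
\end{equation}
This implies that $\|W_t\|>1/q$ with probability $O(q^{s-2n})$. By \eqref{prod} we have $\|dW_t/dt\|\ll1$. The proposition then follows by a union bound over at most $q^2$ values of $t$, spaced $1/q$ apart.

Let $D_l=U-J_A$ for even $l$, and let $D_l$ be its transpose for odd $l$. With indices modulo $s$, the trace in \eqref{moment} is
\begin{equation}\label{trace}
\sum\ \prod_{l=1}^s1_X(x_l)1_X(y_l)\,D_l(x_l,y_l)\,C_t(y_l,v_l)\,C_t(x_{l+1},v_l).
\end{equation}
The matrix $D_l$ does not change $u$, and $C_t$ does not change $a$. So we may take the sum over all \emph{configurations}
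$$x_l=(a_l,u_l),\qquad y_l=(a_{l+1},u_l),\qquad v_l=(a_{l+1},u_l')$$
in $\fq^n$ in which the $u_l$ and $u_l'$ all agree outside the blocks. This index set does not depend on $F$.

We call $u_1,u_1',u_2,u_2',\dots,u_s,u_s'$, in this order, the \emph{checkpoints}. We say that $u_l$ is \emph{isolated} if there are at least $4s$ blocks on each of which $u_l$ differs from all the other $2s-1$ checkpoints. By Lemma \ref{cancel} below, a configuration with an isolated $u_l$ contributes zero to the expectation. We bound the sum of the absolute values of the remaining terms for each fixed $F$.

Bound the last factor $C_t(x_1,v_s)$ by $1$, and read the rest of the term as the weight of a path
$$x_1\to y_1\to v_1\to x_2\to\dots\to y_s\to v_s .$$
The path has $s$ moves weighted by $|D_l|$, a matrix with row sums at most $3$. It also has $2s-1$ passes, traversed forwards or backwards. By \eqref{pass} each pass consists of $b$ \emph{steps}, weighted by symmetric stochastic matrices. Each step fixes the value of the next checkpoint on one block. Call a step a \emph{repeat} if an earlier checkpoint has the same value on that block, and \emph{light} if its weight is at most $3q^{-\gamma}$.

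Suppose that no $u_l$ is isolated. Then there are at least $s(b-4s)$ pairs (checkpoint, block) whose value is shared with another checkpoint. In each class of equal values all members but the first are repeats. So by \eqref{const} there are at least $s(b-4s)/2\ge2sb/5$ repeats. If the term is nonzero, Lemma \ref{heat} and the definition of $C_t$ show that each pass has at most $b/10$ steps that are not light. Hence there are at least $sb/5$ light repeats.

There are $O(1)$ ways to choose the positions of $sb/5$ light repeats, and at most $q^n$ ways to choose $x_1$. Now sum over the moves and steps, starting from the last. At a chosen position there are at most $2s$ possible destinations, so the sum is at most $6sq^{-\gamma}$. At any other position it is at most $3$. The total is $\ll q^{n-\gamma sb/5}\le q^{-2n}$, which proves \eqref{moment}.
\end{proof}

\begin{lemma}\label{cancel}
If some $u_l$ is isolated, the corresponding term of \eqref{trace} has expectation zero.
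\end{lemma}

\begin{proof}
We construct a subspace of $\cP_d$ whose elements, when added to $F$, affect only the factor $D_l(x_l,y_l)$.

Consider the $2(s-2)$ passes from $y_m$ to $v_m$ and from $x_{m+1}$ to $v_m$, with $m\ne l-1,l$. The checkpoint $u_l$ is not an end of any of them. To each of these passes assign two of the $4s$ blocks that isolate $u_l$, using no block twice. Suppose that a pass runs from the checkpoint $u$ to the checkpoint $u'$ and receives the blocks $I_j$ and $I_{j'}$, where $j<j'$. Choose $k\in I_j$ at which $u_l$ differs from $u'$, and $k'\in I_{j'}$ at which $u_l$ differs from $u$. The polynomial
$$\big(\xi(k)-u'(k)\big)\big(\xi(k')-u(k')\big),\qquad \xi\in\fq^B,$$
where $\xi(k)$ denotes the $k$-th coordinate, is nonzero at $\xi=u_l$. It vanishes on every slice of the pass. Indeed, on the $i$-th slice the first factor vanishes if $i>j$, and the second vanishes if $i\le j$.

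Let $h$ be the product of these $2(s-2)$ polynomials, scaled so that $h(u_l)=1$. It is multi-affine of degree $4s-8$. It vanishes at $u_m$ for every $m\ne l$, because each such $u_m$ is an end of one of the passes considered. For $\lambda\in\fq^A$ with $\lambda\cdot(a_{l+1}-a_l)=0$, put
$$H_\lambda(a,u)=h(u)\,\lambda\cdot(a-a_l).$$
This polynomial lies in $\cP_d$. It vanishes
\begin{itemize}
\item on the slices of the passes with $m\ne l-1,l$, and on the $A$-slices through $x_m$ for $m\neq l$, because $h$ does;
\item on the slices of the four remaining passes, including the points $x_l$ and $y_l$, because there $a=a_l$ or $a=a_{l+1}$.
\end{itemize}
So replacing $F$ by $F+H_\lambda$ changes neither the law of $F$ nor any factor of our term other than $D_l(x_l,y_l)$. It suffices to show that this factor has mean zero over $\lambda$ whenever $F(x_l)=F(y_l)=0$.

According to the parity of $l$, the factor is $(U-J_A)\big((\alpha,u_l),(\alpha',u_l)\big)$, where $\alpha,\alpha'$ are $a_l,a_{l+1}$ in some order. For $i\in A$, let $z_i$ be the point of the $A$-slice through $x_l$ that agrees with $\alpha'$ at indices less than $i$ and with $\alpha$ at the other indices of $A$. The sweep of $F+H_\lambda$ carries $(\alpha,u_l)$ to $(\alpha',u_l)$ if and only if
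$$\lambda_i=\lambda_i^0:=\alpha_i-\alpha_i'-\partial_iF(z_i)\qquad\text{for all } i\in A.$$
By \eqref{taylor} and telescoping,
$$\lambda^0\cdot(\alpha'-\alpha)=F(\alpha,u_l)-F(\alpha',u_l)=0 ,$$
so $\lambda^0$ is an admissible value of $\lambda$. There are $q^{|A|-1}$ admissible values if $\alpha\ne\alpha'$, and $q^{|A|}$ if $\alpha=\alpha'$. The mean of the entry of $U$ is therefore exactly the entry \eqref{J} of $J_A$.
\end{proof}

\section{Middle Game}\label{s4}

The endgame concerns times of order $\log q$. A function that violates \eqref{gap} is known to be almost unchanged by the walk only for bounded times. The $\Delta_j$ do not commute, so the spectral theorem does not connect the two ranges, but the maximum principle does.

\begin{proposition}\label{middle}
There is a $t_0=t_0(n)>0$ such that, whenever the conclusion of Proposition \ref{end} holds, every real unit vector $f\in\ell^2(X)$ satisfies
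$$\big|\langle(U-J_A)C_{t_0}f,\,C_{t_0}f\rangle\big|\le\tfrac1{100}.$$
\end{proposition}

\begin{proof}
The function $\varphi(z)=\langle W_zf,f\rangle$ is entire, and \eqref{prod} gives $|\varphi(z)|\le3\cdot4^b$ for $\re z\ge0$. So there is an $L=L(n)$ such that $|\varphi|\le L$ on this half-plane and $|\varphi|\le L/q$ on $[\tau,2\tau]$. Put
$$\omega(z)=c\int_1^2\log\Big|\frac{z+y}{z-y}\Big|\,dy\qquad(\re z\ge0).$$
This function is continuous and bounded, and we fix the absolute constant $c>0$ so that $\omega\le1$. It is harmonic on $\Omega=\{\re z>0\}\setminus[1,2]$, and it vanishes on the imaginary axis and at infinity. For $0<x\le\frac12$ the integrand at $z=x$ is at least $2x/y\ge x$, so $\omega(x)\ge cx$.

The function $\log|\varphi(\tau z)/L|+\omega(z)\log q$ is subharmonic on $\Omega$. Its upper limit at every boundary point, infinity included, is at most $0$. Hence it is at most $0$ on $\Omega$. Since $\tau\le\log q$, we obtain
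$$|\varphi(t)|\le Lq^{-ct/\tau}\le Le^{-ct}\qquad(0<t\le\tau/2).$$
Take $t_0=c^{-1}\log(100L)$, which is at most $\tau/2$ for large $q$.
\end{proof}

\section{Opening}\label{s5}

To use Proposition \ref{middle} we need $C_{t_0}f$ to be close to $f$ when $f$ is almost invariant. The danger is that $f$ is concentrated on points from which many passes were discarded. Such points are rare, but $f$ may have very small support, so we must show that they are rare near \emph{every} point. Set
$$\eta=10^{-3},\qquad N=420,\qquad T=10^6 .$$
For $x\in\fq^n$ let $\pi(x)=1-\sum_vC_{t_0}(x,v)$. This is the probability that a pass of the walk $M_{t_0}$ started at $x$ is discarded. Put
$$Z=\{x\in\fq^n:\pi(x)>\eta\}.$$
Let $S_A$ be the set of $x\in\fq^n$ that are moved by fewer than $T$ of the $R_i$, $i\in A$, and define $S_B$ in the same way. By the \emph{$i$-th line} through $x$ we mean $x+\fq e_i$.

\begin{lemma}\label{sparse}
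With probability $1-O(q^{-n/2})$ the following hold.
\begin{enumerate}
\item For every $x\in\fq^n$, there are fewer than $N$ indices $i\in A$ such that the $i$-th line through $x$ meets $Z\setminus\{x\}$.
\item For every $x\in\fq^n$, there are fewer than $N$ indices $i\in B$ such that the $i$-th line through $x$ meets $S_A\setminus\{x\}$.
\item Distinct points of $S_A\cap S_B$ differ in at least five coordinates.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal Q$ be the space of sums $Q=Q_1+\dots+Q_b$, where $Q_j$ is multi-affine in the variables of $I_j$ and has no constant term. Fix a point $y$ and a polynomial $F'$ of Markoff type. Choose $Q\in\mathcal Q$ uniformly, and run a pass of the walk $M_{t_0}$ of $F'+Q$ from $y$. Among $Q_1,\dots,Q_b$, only $Q_j$ affects the involutions of $I_j$. So $Q_j$ is independent of everything that happens before step $j$. By Lemma \ref{free}, the conditional probability that $y^{(j-1)}$ is not $I_j$-free is at most $3q^{-1/2}$. Hence the mean of $\pi(y)$ is $O(q^{-b/20})$, and $y\in Z$ with probability $O(q^{-b/20})$.

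Now fix a point $x^0$ and $N$ points $y_\nu=x^0+c_\nu e_{i_\nu}$, with $c_\nu\ne0$ and distinct $i_\nu\in A$. The law of $F$ is unchanged if we add to it
$$\sum_{\nu=1}^Nc_\nu^{-1}\,(x_{i_\nu}-x^0_{i_\nu})\,Q^{(\nu)},$$
where the $Q^{(\nu)}$ are independent and uniform in $\mathcal Q$. On the $B$-slice through $y_\nu$ the added polynomial equals $Q^{(\nu)}$, and whether $y_\nu\in Z$ depends only on this slice. Given the original $F$, the $N$ events $y_\nu\in Z$ are therefore independent. They all occur with probability $\ll q^{-Nb/20}=q^{-21b}\le q^{-3n}$. There are $O(q^{n+N})$ choices of $x^0$ and the $y_\nu$, and (1) follows.

For (2) we repeat this argument with $i_\nu\in B$, taking for $\mathcal Q$ the space of linear forms in the variables of $A$. Whether $y\in S_A$ depends only on the $A$-slice through $y$. Adding a uniform linear form makes the derivatives $\partial_iF(y)$, $i\in A$, independent and uniform. So $y\in S_A$ with probability $O(q^{T-|A|})$, which is again $O(q^{-b/20})$.

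For (3), suppose that $y$ and $y'$ differ in the coordinate $k$. The coefficients of $x_i$ and $x_ix_k$ in $G$ show that the $2(n-1)$ values $\partial_iF(y)$, $\partial_iF(y')$, $i\ne k$, are independent and uniform. If $y,y'\in S_A\cap S_B$, then all but at most $4T$ of these values vanish. This has probability $O(q^{4T-2(n-1)})$. There are $O(q^{n+4})$ pairs that differ in at most four coordinates, and $4T+6\le n/2$.
\end{proof}

\begin{proposition}\label{open}
There is a $\delta_0=\delta_0(n)>0$ with the following property. Assume the conclusions of Lemma \ref{sparse}. If $f$ is a real unit vector supported on $X^*$ and $\|f\circ R_i-f\|\le\delta\le\delta_0$ for all $i$, then
$$\|C_{t_0}f-f\|\le\tfrac1{20}.$$
\end{proposition}

\begin{proof}
The probability measure $\mu=f^2$ satisfies $\|\mu\circ R_i-\mu\|_1\le2\delta$. So applying $R_i$ changes the measure of any set by at most $2\delta$. We first bound $\mu(Z)$.

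For $i\in A$ let $Z_i$ be the set of points of $Z$ moved by $R_i$. Each point of $Z\setminus S_A$ lies in at least $T$ of the $Z_i$. By (1), each point of $\fq^n$ lies in fewer than $N$ of the sets $R_iZ_i$. Therefore
$$T\mu(Z\setminus S_A)\le\sum_{i\in A}\mu(Z_i)\le N+O(\delta).$$
In the same way (2) gives $T\mu(S_A\setminus S_B)\le N+O(\delta)$.

There remains the set $Y=S_A\cap S_B\cap X^*$. Each $x\in Y$ is nonsingular, so we can choose an index $i(x)$ with $R_{i(x)}x\ne x$. By (3) the point $R_{i(x)}x$ is not in $S_A\cap S_B$, so at least $T$ of the $R_j$ move it. Thus $x$ lies in at least $T$ of the sets
$$Y_{ij}=\{x\in Y:\ i(x)=i,\ R_jR_ix\ne R_ix\}.$$
The sets $R_jR_iY_{ij}$ are pairwise disjoint. Indeed, $R_jR_ix$ differs from $x$ in at most two coordinates, so by (3) it determines $x$. It then determines $i=i(x)$, and finally $j$, the one coordinate in which it differs from $R_ix$. Hence $T\mu(Y)\le1+O(\delta)$. Adding the three estimates, we get
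$$\mu(Z)\le\frac{2N+1}T+O(\delta)\le\eta+O(\delta).$$

Write $M=M_{t_0}$ and $C=C_{t_0}$. In both $\ell^1$ and $\ell^2$ the operators $e^{-t\Delta_j}$ are contractions, and $\|e^{-t\Delta_j}g-g\|\le t\|\Delta_jg\|$. It follows that $\|Mf-f\|\ll\delta$ and $\|M\mu-\mu\|_1\ll\delta$. The matrix $M-C$ lies entrywise between $0$ and $M$, and its row sums are the numbers $\pi(x)$. By the Cauchy--Schwarz inequality, and since $M$ is doubly stochastic,
$$\|(M-C)f\|^2\le\sum_x\pi(x)\,(M\mu)(x)\le\eta+\sum_{x\in Z}(M\mu)(x)\le2\eta+O(\delta).$$
As $\sqrt{2\eta}<\frac1{20}$, the proposition follows.
\end{proof}

\section{Proofs of Theorems \ref{t1} and \ref{t2}}\label{s6}

\begin{proof}[Proof of Theorem \ref{t1}]
With probability $1-O(q^{-n/3})$ the conclusions of Propositions \ref{inc} and \ref{end} and of Lemma \ref{sparse} hold, both as stated and with $A$ and $B$ exchanged. Assume that they do. Put $\delta=\min(\delta_0,\frac1{100n})$ and $\ve=\delta^2$.

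Suppose that \eqref{gap} fails for a real unit vector $f$ on $X^*$ with sum zero. Extend $f$ by zero to $X$. Then $\|f\circ R_i-f\|\le\delta$ for all $i$, so $\langle Uf,f\rangle\ge1-n\delta\ge0.99$. We have $\|U-J_A\|\le3$, and $\|C_{t_0}\|\le1$ because $0\le C_{t_0}\le M_{t_0}$ entrywise. Propositions \ref{middle} and \ref{open} now give
$$|\langle(U-J_A)f,f\rangle|\le\tfrac1{100}+2\cdot3\cdot\tfrac1{20}=0.31 .$$
So $\langle J_Af,f\rangle\ge0.68$, and likewise $\langle J_Bf,f\rangle\ge0.68$. This contradicts Proposition \ref{inc}.
\end{proof}

For a fixed polynomial in more variables, the coordinates outside a slice take over the role of the random coefficients. Write the multi-affine part of $F$ as $\sum_Ic_Ix^I$, where $x^I=\prod_{i\in I}x_i$. Let $K_0=\{1,\dots,n_0\}$ and $K_i=K_0\cup\{i\}$ for $n_0<i\le n$. We define $\mathcal U$ by requiring that
\begin{equation}\label{rank}
\operatorname{rank}\,\big(c_{I\cup\{j\}}\big)_{I\subset K,\ j\notin K}=2^{|K|}\qquad\text{for } K=K_0,K_{n_0+1},\dots,K_n .
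\end{equation}
The entries of each matrix are distinct coefficients of $F$. So $\mathcal U$ is open and nonempty for $n\ge n_1=n_0+1+2^{n_0+1}$.

\begin{proof}[Proof of Theorem \ref{t2}]
Implied constants may now depend on $F$. We may assume that $p$ is large, taking $\cC(p)$ empty otherwise. Put $X=X_F(p)$, and let $K$ be one of the sets in \eqref{rank}. On the $K$-slice with outer coordinates $u$, the polynomial $F$ restricts to
$$F_u=\sum_{i\in K}x_i^2+\sum_{I\subset K}\theta_I(u)\,x^I .$$
Call the slice \emph{good} if $F_u$ has at least $\frac12p^{|K|-1}$ zeros over $\fp$, none of them is singular, and their Vieta graph is an $\ve(|K|)$-expander.

A uniformly random coefficient vector $\theta\in\fp^{2^{|K|}}$ violates these conditions with probability $O(1/p)$. For the first condition this is Chebyshev's inequality, since the values at distinct points are pairwise independent. For the second, a given point is a singular zero with probability $p^{-|K|-1}$. For the third we use Theorem \ref{t1} with $d=|K|$.

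The Jacobian matrix of $u\mapsto\theta(u)$ at $u=0$ is the matrix in \eqref{rank}. So one of its maximal minors is a nonzero polynomial modulo $p$, and this minor vanishes on a proportion $O(1/p)$ of the $u$. Fix the coordinates of $u$ that do not index columns of the minor. By B\'ezout's theorem each value of $\theta$ then has $O(1)$ preimages at which the minor is nonzero. It follows that all but a proportion $O(1/p)$ of the $K$-slices are good. A slice contains at most $2p^{|K|-1}$ points of $X$. Hence $|X|\asymp p^{n-1}$, and only $O(p^{n-2})$ points of $X$ lie in slices that are not good.

For $S\subset X$ let $e(S)$ be the number of edges between $S$ and $X\setminus S$, and put $\beta=e(S)+p^{n-2}$. We claim that
\begin{equation}\label{iso}
\min(|S|,|X\setminus S|)\ll\beta .
\end{equation}
Let $g_K:\fp^n\to\{0,1\}$ be constant on each $K$-slice and equal there to a most frequent value of $1_S$ on the points of $X$. Applying \eqref{gap} in each good slice, we see that $1_S\ne g_K$ at only $O(\beta)$ points of $X$. So $g_{K_0}$ and $g_{K_i}$ differ at $O(\beta)$ points of $X$. Both functions are constant on $K_0$-slices, and a good $K_0$-slice has $\gg p^{n_0-1}$ points of $X$. They therefore differ on a proportion $O(\beta/p^{n-1})$ of all $K_0$-slices.

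Regard these functions as functions of $u\in\fp^{n-n_0}$. Choose $u$ and $u'$ independently and uniformly, and pass from one to the other by changing one coordinate at a time. Each intermediate point is uniformly distributed, and $g_{K_i}$ is unaffected when the coordinate $i$ changes. Hence $g_{K_0}(u)\ne g_{K_0}(u')$ with probability $O(\beta/p^{n-1})$. This means that $g_{K_0}$, and with it $1_S$, is constant outside $O(\beta)$ points of $X$, which is \eqref{iso}.

By \eqref{iso} there is a constant $L$ such that $|S|\le L(e(S)+p^{n-2})$ whenever $|S|\le\frac23|X|$. Let $S_0$ be a largest set, possibly empty, with $|S_0|\le\frac23|X|$ and $e(S_0)\le|S_0|/(2L)$. Then $|S_0|\le2Lp^{n-2}$. Put $\cC(p)=X\setminus S_0$.

Let $S\subset\cC(p)$ be nonempty, with $|S|\le\frac12|\cC(p)|$. Then $|S\cup S_0|\le\frac23|X|$, so the maximality of $S_0$ gives $e(S\cup S_0)>(|S|+|S_0|)/(2L)$. The number of edges from $S$ to $\cC(p)\setminus S$ is at least $e(S\cup S_0)-e(S_0)>|S|/(2L)$, as required.
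\end{proof}

\begin{thebibliography}{GHSSV09}

\bibitem[BG08]{BG08} J.~Bourgain and A.~Gamburd, Uniform expansion bounds for Cayley graphs of $\mathrm{SL}_2(\fp)$, Ann. of Math. 167 (2008), 625--642.

\bibitem[BGS16a]{BGS16a} J.~Bourgain, A.~Gamburd and P.~Sarnak, Markoff triples and strong approximation, C. R. Math. Acad. Sci. Paris 354 (2016), 131--135.

\bibitem[BGS16b]{BGS16b} J.~Bourgain, A.~Gamburd and P.~Sarnak, Markoff surfaces and strong approximation: 1, arXiv:1607.01530.

\bibitem[BGS26]{BGS26} J.~Bourgain, A.~Gamburd and P.~Sarnak, Strong approximation and Diophantine properties of Markoff triples, J. Amer. Math. Soc. 39 (2026), 177--204.

\bibitem[BS87]{BS87} A.~Broder and E.~Shamir, On the second eigenvalue of random regular graphs, 28th Annual Symposium on Foundations of Computer Science (1987), 286--294.

\bibitem[CK22]{CK22} P.-E.~Caprace and M.~Kassabov, Tame automorphism groups of polynomial rings with property (T) and infinitely many alternating group quotients, arXiv:2210.00730.

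\bibitem[Che24]{Che24} W.~Y.~Chen, Nonabelian level structures, Nielsen equivalence, and Markoff triples, Ann. of Math. 199 (2024), 301--443.

\bibitem[Che26]{Che26} W.~Y.~Chen, Stable reduction and large Nielsen orbits on generalized Markoff surfaces, arXiv:2610.16407.

\bibitem[dCL22]{dCL22} M.~de Courcy-Ireland and S.~Lee, Experiments with the Markoff surface, Exp. Math. 31 (2022), 814--829.

\bibitem[dCM21]{dCM21} M.~de Courcy-Ireland and M.~Magee, Kesten--McKay law for the Markoff surface mod $p$, Ann. H. Lebesgue 4 (2021), 227--250.

\bibitem[GHSSV09]{GHSSV09} A.~Gamburd, S.~Hoory, M.~Shahshahani, A.~Shalev and B.~Vir\'ag, On the girth of random Cayley graphs, Random Structures Algorithms 35 (2009), 100--117.

\bibitem[Jab26]{Jab26} E.~Jabara, Connectivity of Markoff graphs modulo primes, arXiv:2612.36937.

\bibitem[Kes59]{Kes59} H.~Kesten, Symmetric random walks on groups, Trans. Amer. Math. Soc. 92 (1959), 336--354.

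\bibitem[Kin26]{Kin26} N.~Kingsbury-Neuschotz, Strong approximation for the relative character variety of the four-times punctured sphere, arXiv:2603.04096.

\bibitem[LW54]{LW54} S.~Lang and A.~Weil, Number of points of varieties in finite fields, Amer. J. Math. 76 (1954), 819--827.

\bibitem[MYY26]{MYY26} J.~Ma, M.~Yang and Z.~Yang, Sharp vertex connectivity of the Markoff graphs modulo $p$, arXiv:2608.07880.

\bibitem[Mar25]{Mar25} D.~E.~Martin, A new proof of Chen's theorem for Markoff graphs, Invent. Math. (2025).

\bibitem[MOP19]{MOP19} S.~Mohanty, R.~O'Donnell and P.~Paredes, Explicit near-Ramanujan graphs of every degree, arXiv:1909.06988.

\bibitem[SY26]{SY26} S.~Satake and Y.~Yamasaki, On the giant component in Markoff--Hurwitz graphs, arXiv:2612.28602.

\bibitem[SBT17]{SBT17} D.~Sutter, M.~Berta and M.~Tomamichel, Multivariate trace inequalities, Comm. Math. Phys. 352 (2017), 37--58.

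\bibitem[Vyu25]{Vyu25} I.~V.~Vyugin, On the structure of solutions graph of the Markoff--Hurwitz equation and recurrence sequences, arXiv:2509.19289.

\end{thebibliography}
\end{document}
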